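\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\G}{\mathcal{G}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\HH}{\mathbb{H}^2}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Int}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ques}{Question}
\newtheorem*{thmbelow}{Theorem \ref{thm:Below}}
\newtheorem*{thmabove}{Theorem \ref{thm:Above}}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Pairwise crossing lifts of geodesics]{Sharp threshold for the number of pairwise crossing lifts of geodesics on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count closed geodesics on a closed hyperbolic surface, given a bound $L$ on length and a bound $k$ on the number of lifts that cross pairwise. The count is polynomial in $L$ for constant $k$, and is subexponential exactly when $k=o(\sqrt L)$. We locate the point at which it catches up with the count of all closed geodesics. If $k\le(1-\epsilon)\sqrt{L/|\chi|}$, where $\chi$ is the Euler characteristic, then an exponentially small proportion of geodesics is counted. If $k\ge(1+\epsilon)\sqrt{L/|\chi|}$, then almost all are. In particular, the cube complex dual to a typical closed geodesic of length $L$ has dimension $(1+o(1))\sqrt{L/|\chi|}$.
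\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $\S=\Gamma\backslash\HH$ be a closed, oriented hyperbolic surface with Euler characteristic $\chi$. Write $\G^c(L)$ for the set of primitive, unoriented closed geodesics $\gamma$ with length $l(\gamma)\le L$. Sapir \cite{Sap1} asked how many of these have self-intersection number $i(\gamma,\gamma)$ at most $K(L)$, and showed that the growth passes from polynomial to exponential as $K$ increases.

The number $i(\gamma,\gamma)$ counts crossing \emph{pairs} of lifts of $\gamma$, up to the action of $\Gamma$. We study the largest \emph{family} of lifts that all cross one another. Set
\[
 \omega(\gamma)=\max\{k \mid \gamma \text{ has $k$ lifts to $\HH$, any two of which cross}\}
\]
and
\[
 \G^c_\omega(L,k)=\{\gamma\in\G^c(L)\mid \omega(\gamma)\le k\}.
\]
The geodesic $\gamma$ is simple exactly when $\omega(\gamma)=1$. In general, $\omega(\gamma)$ is the dimension of the CAT(0) cube complex dual to $\gamma$ \cite{Sag}.

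\begin{ques}
How does $\#\G^c_\omega(L,k)$ grow when $k$ varies with $L$, and for which $k$ does it catch up with $\#\G^c(L)$?
\end{ques}

Our two main theorems answer the second part exactly.

\begin{theorem}\label{thm:Below}
For every $\epsilon>0$ there is a $\delta>0$ so that, for all large $L$,
\[
 k\le(1-\epsilon)\sqrt{L/|\chi|}\quad\Longrightarrow\quad \#\G^c_\omega(L,k)\le e^{(1-\delta)L}.
\]
\end{theorem}

\begin{theorem}\label{thm:Above}
For every $\epsilon>0$, as $L\to\infty$,
\[
 k\ge(1+\epsilon)\sqrt{L/|\chi|}\quad\Longrightarrow\quad \#\G^c_\omega(L,k)\sim\#\G^c(L)\sim\frac{e^L}{2L}.
\]
\end{theorem}

Almost every $\gamma\in\G^c(L)$ has length $(1-o(1))L$, so together they give a law of large numbers.

\begin{cor}\label{cor:Dimension}
For a proportion $1-o(1)$ of the geodesics $\gamma\in\G^c(L)$, the cube complex dual to $\gamma$ has dimension
\[
 \omega(\gamma)=(1+o(1))\sqrt{l(\gamma)/|\chi|}.
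\]
\end{cor}

The constant depends only on the topology of $\S$. Below the threshold we have the following bounds.

\begin{theorem}\label{thm:Transition}
There is a constant $C=C(\S)$ so that, for all $k,L\ge1$,
\[
 \#\G^c_\omega(L,k)\le\left(2+\frac{L}{k^2}\right)^{Ck^2}.
\]
If $k\to\infty$ and $L\ge|\chi|k^2$, then also $\#\G^c_\omega(L,k)\ge e^{(1-o(1))|\chi|k^2}$.
\end{theorem}

So the count is polynomial for constant $k$, and subexponential exactly when $k=o(\sqrt L)$. For $k=c\sqrt L$, its exponential growth rate is positive, is less than $1$ when $c<|\chi|^{-1/2}$, and equals $1$ when $c\ge|\chi|^{-1/2}$. We do not determine the rate for $c<|\chi|^{-1/2}$. Nor do we claim new bounds for the count by $i(\gamma,\gamma)$.

\subsection{Previous results}
The asymptotic $\#\G^c(L)\sim e^L/2L$ is due to Huber \cite{Hub}. At the other extreme, Mirzakhani \cite{Mir} proved that the number of simple closed geodesics is asymptotic to a multiple of $L^{3|\chi|}$. Geodesics with a fixed number of self-intersections were counted in \cite{ES,Mir2}. For varying $K$, Sapir gave lower and upper bounds in \cite{Sap1,Sap2}, and Aougab and Souto \cite{AS} bounded the number of mapping class group orbits above and below by exponentials in $\sqrt K$.

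Lalley \cite{Lal} proved the counterpart of Corollary \ref{cor:Dimension} for self-intersections: a typical geodesic has about $l(\gamma)^2/(2\pi^2|\chi|)$ of them. Combined with our result, this gives $\omega(\gamma)^4\sim 2\pi^2\, i(\gamma,\gamma)/|\chi|$ for typical $\gamma$. Athreya, Lalley, Sapir and Wroten \cite{ALSW} showed that, at microscopic scale, a random geodesic looks like a Poisson line process. Such local statements do not determine $\omega$, which is a maximum over families whose size grows with $L$. Bounds on families of pairwise crossing lifts have long been used in geometric group theory, see \cite{Sag,RS}. We know of no earlier estimate for the typical size of $\omega$.

Our problem is a version of Ulam's problem on increasing subsequences. Let $\Lambda_n$ be the length of the longest increasing subsequence of a uniformly random permutation of $n$ letters. Then $\Lambda_n\sim2\sqrt n$ \cite{LS,VK}. We use the following tail bounds \cite[Theorems 1 and 2]{DZ2}. For each $\eta>0$ there is a $c>0$ so that, for large $n$,
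\begin{equation}\label{eq:Ulam}
 \mathbb P\big(\Lambda_n\le(2-\eta)\sqrt n\big)\le e^{-cn},\qquad
 \mathbb P\big(\Lambda_n\ge(2+\eta)\sqrt n\big)\le e^{-c\sqrt n}.
\end{equation}

Several of our tools come from elsewhere. Tableaux were used to study crossings of chords in \cite{CDDSY}. Encoding cyclic words by sorting their shifts goes back to \cite{GR}. Integrals like the one in Section \ref{sec:Sum} count matrix invariants, and give the Hagedorn transition of \cite{Sun}. Our nice boxes are modeled on the nice sets of one-dimensional dynamics \cite{RL}. Covering an increasing sequence by small boxes is the method of \cite{BB,DZ1}.

\subsection{Idea of proof}
The constant comes from the following picture. The lifts of a typical geodesic of length $L$ resemble random lines of intensity $z=L/(\pi^2|\chi|)$ with respect to the Liouville measure $m$. In endpoint coordinates, a pairwise crossing family is an increasing sequence. Such a sequence should collect $2\sqrt z$ lines per unit of $\sqrt{dm}$ along its path. The longest closed paths have length $\pi/2$, and the pencil of lines through a point is one of them. The product $2\sqrt z\cdot\pi/2$ is $\sqrt{L/|\chi|}$.

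The lifts are far from independent, since all of them are determined by $O(L)$ bits. The proofs deal with this as follows.
\begin{itemize}
 \item In Section \ref{sec:Model}, we attach a pair of Young tableaux to the lifts of $\gamma$ that lie in a box. A small part of this data, which we call the code, already determines $\gamma$ (Lemma \ref{lem:Injective}). Counting codes gives the upper bound in Theorem \ref{thm:Transition}.
 \item In Section \ref{sec:Below}, we sum $e^{-l(\gamma)}$ over codes. The sum is bounded by an integral over the unitary group $U(k)$, which we compare with the distribution of $\Lambda_n$. This gives Theorem \ref{thm:Below}.
 \item In Section \ref{sec:Above}, we cut a typical geodesic into nearly independent pieces, and bound all pairwise crossing families at once. This gives Theorem \ref{thm:Above}.
\end{itemize}

\section{A combinatorial model for lifts in a box}\label{sec:Model}

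Throughout, $C$ denotes a positive constant that depends only on $\S$ and may change from line to line. We write $f\asymp g$ if $f/g$ lies between two such constants. We may assume that $k$ is an integer.

\subsection{Lines and boxes}
We use the disk model of $\HH$ with center $o$, and identify its boundary with $\mathbb R/2\pi\mathbb Z$. A \textbf{line} is a complete, unoriented geodesic in $\HH$. A \textbf{clique} is a finite set of pairwise crossing lines. Distinct lifts of closed geodesics never share an endpoint.

The Liouville measure on lines with endpoints $u,v$ is
\[
 dm=\frac{du\,dv}{4\sin^2\frac{v-u}2}.
\]
In upper half-plane coordinates it is $dx\,dy/(x-y)^2$. The lines crossing a unit segment have measure $1$. Let $\nu$ be the Liouville probability measure on $T^1\S$. Since $\S$ has area $2\pi|\chi|$, the lift of $\nu$ to $T^1\HH$ is
\begin{equation}\label{eq:Liouville}
 \frac{dm\,dt}{2\pi^2|\chi|},
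\end{equation}
where $t$ is arclength and each line occurs with both orientations.

Given disjoint closed arcs $I$ and $J$ of the circle, the \textbf{box} $B=I\times J$ is the set of lines joining $I$ to $J$. We call $I$ and $J$ its \textbf{ends}. If $E$ is one end, then $\bar E$ is the other. We order each end counterclockwise. Two lines of $B$ with distinct endpoints cross exactly when their endpoints come in the same order in both ends. For an arc $a\subset E$, let $B_a$ be the set of lines of $B$ with an endpoint in $a$.

We also need to know how $\Gamma$ distorts the circle. For $g\in\Gamma\setminus\{1\}$, let $D=d(o,go)$, and let $\xi_g$ be the direction of $g^{-1}o$ as seen from $o$. Then
\begin{equation}\label{eq:Derivative}
 |g'(\zeta)|=\big(\cosh D-\sinh D\cos(\zeta-\xi_g)\big)^{-1}.
\end{equation}
Suppose that a line $P$ and its image $gP$ both pass within a fixed distance of $o$, and that $D$ is large. Then $P$ passes near $g^{-1}o$. So it has one endpoint $u$ within $Ce^{-D}$ of $\xi_g$, while its other endpoint $v$ is a definite distance from $\xi_g$. By \eqref{eq:Derivative}, we have $|g'|\asymp e^D$ within $Ce^{-D}$ of $\xi_g$. At a definite distance from $\xi_g$, we have $|g'|\asymp e^{-D}$, and $\log|g'|$ has bounded derivative. We say that $g$ \textbf{expands} $u$ and \textbf{contracts} $v$. In this case $g^{-1}$ expands $gv$ and contracts $gu$.

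\subsection{Turning lines into tableaux}
Let $Z\subset B$ be a finite set of lines with distinct endpoints. The orders of the two ends define a permutation. Let $\lambda(Z)$ be its Robinson--Schensted shape, which does not depend on which end is listed first. For an end $E$, let $T_E(Z)$ be the standard tableau that records how the shape grows as the lines are added in the order of $E$. We use the following standard facts; see \cite{Ful}, and \cite[Section 2]{Hai} for dual equivalence.
\begin{enumerate}
 \item[(T1)] The first row $\lambda_1(Z)$ is the size of the largest clique in $Z$. The tableaux $T_I(Z)$ and $T_J(Z)$ determine the permutation.
 \item[(T2)] For an arc $a\subset E$, the entries of $T_E(Z)$ coming from endpoints in $a$ form a skew tableau, the \textbf{piece} over $a$. Its rectification is $T_E(Z\cap B_a)$.
 \item[(T3)] Dual equivalence of skew standard tableaux is generated by elementary involutions $d_i$, which act on the entries $i-1,i,i+1$ and commute with rectification. A skew standard tableau is determined by its dual equivalence class and its rectification. The number of classes of shape $\rho/\kappa$ whose rectifications have shape $\mu$ is the Littlewood--Richardson coefficient $c^\rho_{\kappa\mu}$.
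 \item[(T4)] Take three lines of $Z$ that are consecutive in the order of $E$. An \textbf{$E$-move} exchanges the $E$-endpoints of two adjacent ones, provided that the $\bar E$-endpoint of the third lies between their $\bar E$-endpoints. This is a Knuth relation. It fixes $T_{\bar E}(Z)$ and changes $T_E(Z)$ by the corresponding $d_i$. Every non-trivial action of a $d_i$ on $T_E(Z)$ arises in this way.
\end{enumerate}

\begin{defi}
Let $\PP$ be a family of arcs in $E$ with disjoint interiors, and suppose these interiors contain all $E$-endpoints of $Z$ and $Z'$. We write $Z\sim_\PP Z'$ if, for every $a\in\PP$, the two sets have the same number of endpoints in $a$, and the pieces of $T_E(Z)$ and $T_E(Z')$ over $a$ are dual equivalent.
\end{defi}

\begin{lem}[Restriction]\label{lem:Restriction}
Let $\PP$ be a family of arcs in $E$ and $\QQ$ a family in $\bar E$. If $Z\sim_\PP Z'$ and $Z\sim_\QQ Z'$, then $Z\cap B_b\sim_\PP Z'\cap B_b$ for every $b\in\QQ$.
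\end{lem}

\begin{proof}
By (T3) and (T4), we can turn $Z$ into a set with the same two tableaux as $Z'$, using $E$-moves inside arcs of $\PP$ and $\bar E$-moves inside arcs of $\QQ$. The resulting set has the same permutation as $Z'$, and the same number of endpoints in each arc. So it is enough to check that one such move preserves the $\sim_\PP$ class of $Z\cap B_b$.

An $\bar E$-move inside $b$ is an $\bar E$-move of $Z\cap B_b$. It changes neither $T_E(Z\cap B_b)$ nor the set of $E$-endpoints of $Z\cap B_b$. An $\bar E$-move inside another arc does not affect $Z\cap B_b$.

Now take an $E$-move inside an arc of $\PP$. If both exchanged lines lie in $B_b$, then so does the third, because $b$ is an arc. In that case we have an $E$-move of $Z\cap B_b$ inside the same arc of $\PP$. Otherwise, at most one line of $Z\cap B_b$ is affected. Its endpoint stays in the same arc of $\PP$ and passes no other endpoint of $Z\cap B_b$, so the class is unchanged.
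\end{proof}

\begin{lem}[Refinement]\label{lem:Refinement}
Suppose that every arc of $\PP'$ lies in an arc of $\PP$. If $Z\sim_\PP Z'$, and $Z\cap B_a\sim_{\PP'}Z'\cap B_a$ for every $a\in\PP$, then $Z\sim_{\PP'}Z'$.
\end{lem}

\begin{proof}
Let $U$ and $U'$ be the pieces over $a\in\PP$. By (T2), their rectifications are related by a sequence of involutions $d_i$, each acting inside an arc of $\PP'$. Apply the same sequence to $U$. The result is dual equivalent to $U'$ and has the same rectification. By (T3), it equals $U'$.
\end{proof}

\subsection{Injective correspondence for closed geodesics}

\begin{defi}\label{def:Band}
A \textbf{band system} consists of the following data.
\begin{itemize}
 \item There are finitely many boxes. Each end of each box carries a countable family of arcs with disjoint interiors, called \textbf{blocks}.
 \item There is an involution $a\mapsto a^*$ on blocks, without fixed points. We write $E_a$ for the end opposite to the one containing $a^*$.
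 \item There are elements $g_a\in\Gamma$, with $g_{a^*}=g_a^{-1}$, so that $g_a$ maps $B_{a^*}$ onto $B_a$ and maps $E_a$ onto $a$.
\end{itemize}
Blocks are the arcs of generation $1$. The arcs of generation $j+1$ inside $a$ are the images under $g_a$ of the arcs of generation $j$ in $E_a$. We require that their lengths tend uniformly to $0$ as $j\to\infty$.

A \textbf{configuration} $Z$ is a choice, in each box, of a finite set of lines with distinct endpoints. We require that every endpoint be interior to a block, and that $g_a(Z\cap B_{a^*})=Z\cap B_a$ for all $a$. The \textbf{code} of $Z$ lists the dual equivalence class of the piece over each block.
\end{defi}

\begin{lem}\label{lem:Injective}
Two configurations with the same code have the same endpoints.
\end{lem}

\begin{proof}
Let $\PP_j$ denote the arcs of generation $j$. By invariance, every endpoint of a configuration is interior to an arc of each generation. We show by induction that $Z\sim_{\PP_j}Z'$ at every end. For $j=1$, this is the hypothesis.

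Assume it for $j$, and let $a$ be a block. Apply Lemma \ref{lem:Restriction} with the family $\PP_j$ in $E_a$, the family $\PP_1$ in the opposite end, and $b=a^*$. This gives
\[
 Z\cap B_{a^*}\sim_{\PP_j}Z'\cap B_{a^*}
\]
at the end $E_a$. The map $g_a$ preserves the order of both ends, so $Z\cap B_a\sim_{\PP_{j+1}}Z'\cap B_a$. This holds for every block $a$. By Lemma \ref{lem:Refinement}, $Z\sim_{\PP_{j+1}}Z'$.

So $Z$ and $Z'$ have the same number of endpoints in every arc of every generation. The lengths of these arcs tend to $0$, and the lemma follows.
\end{proof}

\subsection{Counting codes}\label{sec:CountingCodes}
We now prove the upper bound in Theorem \ref{thm:Transition}. The geodesic flow on $T^1\S$ has a Markov partition into finitely many connected rectangles \cite{Rat1}. Lift each rectangle to $T^1\HH$ and record forward and backward endpoints. This gives a box. Each branch of the first return map pairs a block in a forward end with a block in a backward end, by a deck transformation. We obtain a band system with a finite number $M$ of blocks.

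Each side of a rectangle lies in one weak stable or unstable leaf. So only finitely many closed orbits meet a side. Choose an orientation for every $\gamma\in\G^c(L)$. With finitely many exceptions, the crossings of $\gamma$ with the rectangles form a non-empty configuration with at most $CL$ lines. By Lemma \ref{lem:Injective}, its code determines $\gamma$.

If $\omega(\gamma)\le k$, then all shapes have at most $k$ columns, by (T1). Littlewood--Richardson coefficients are invariant under transposition. So by (T3), the number of codes is at most the number of ways to choose, for each block, a Littlewood--Richardson tableau with at most $k$ rows, the skew shapes in each end fitting together in order. Such a choice is determined by the number of entries equal to $j$ in row $i$ over each block, for $i,j\le k$. These are $Mk^2$ non-negative integers with sum at most $CL$. Therefore,
\[
 \#\G^c_\omega(L,k)\le C+\binom{\lfloor CL\rfloor+Mk^2}{Mk^2}\le C+\left(e+\frac{eCL}{Mk^2}\right)^{Mk^2},
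\]
which is the required bound. \qed

\section{Counting geodesics below the threshold}\label{sec:Below}

This section proves the first main theorem.

\begin{thmbelow}
For every $\epsilon>0$ there is a $\delta>0$ so that $\#\G^c_\omega(L,k)\le e^{(1-\delta)L}$ whenever $L$ is large and $k\le(1-\epsilon)\sqrt{L/|\chi|}$.
\end{thmbelow}

\subsection{Proof summary}
\begin{itemize}
 \item We place small boxes along the pencil of lines through $o$, so that lines in different boxes always cross. We adjust them so that each one meets its own translates in a Markov pattern (Lemma \ref{lem:NiceBoxes}).
 \item Each such box carries a band system. The length of a geodesic is bounded below in terms of its code (Lemma \ref{lem:Length}).
 \item Among geodesics with $n$ lifts in the box, those with no clique of size close to $2\sqrt n$ have exponentially small total weight (Lemma \ref{lem:Sum}).
 \item The cliques in the different boxes combine into one large clique.
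\end{itemize}

\subsection{Building nice boxes}
A \textbf{return} of a box $B$ is an element $g\in\Gamma\setminus\{1\}$ with $gB\cap B\neq\emptyset$.

\begin{defi}
Let $0<\theta<1/10$. A box $B$ is \textbf{$\theta$-nice} if each end is at least $1-\theta$ times as long as the other, and if for every return $g$ there are ends $E,E'$ with
\[
 gE\subset\Int E',\qquad g^{-1}\bar E'\subset\Int\bar E,
\]
\[
 \max_E|g'|\le\theta,\qquad \max_E|g'|\le(1+\theta)\min_E|g'|.
\]
\end{defi}

\begin{lem}\label{lem:NiceBoxes}
For every $\theta$ there are $r>0$ and $\theta$-nice boxes $B^{1},\dots,B^{N}$ so that $2rN\ge(1-\theta)\pi$, each box has $m(B^{i})\ge(1-\theta)^2r^2$, and lines in different boxes always cross.
\end{lem}

\begin{proof}
Choose $D_0$ large in terms of $\theta$, and then $r$ small. For a center $\xi$ and $s>0$, let $B(s)$ be the box whose ends are $[\xi-sr,\xi+sr]$ and the antipodal arc. We write $E(s)$ for an end of $B(s)$.

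Only finitely many lines through $o$ are preserved by a non-trivial $g$ with $d(o,go)\le D_0$. By compactness, for small $r$ we can therefore choose $N\ge(1-\theta)\pi/2r$ centers with two properties. First, the arcs $[\xi-r,\xi+r]$ are disjoint and lie in $(0,\pi)$. Second, every return $g$ of every $B(3)$ has $d(o,go)>D_0$. By the first property, lines in different boxes $B(1)$ cross. The density of $m$ is at least $1/4$. So it is enough to find a nice box inside each $B(1)$ whose ends have length at least $2(1-\theta)r$.

Fix a center, and let $g$ be a return of $B(1)$. By the discussion after \eqref{eq:Derivative}, $g$ contracts one end $E(3)$ by a factor of at most $Ce^{-D_0}$, and $|g'|$ varies on it by a factor of at most $1+Cr$. The arc $gE(1)$ meets an end $E'(1)$. Likewise, $g^{-1}\bar E'(3)$ is a tiny arc that meets $\bar E(1)$. Hence
\begin{equation}\label{eq:Cover}
 g\bar E(3)\supset\bar E'(3).
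\end{equation}
Let $A_g$ be the interior of $gE(1.1)$, and let $2A_g$ be the concentric arc of twice the length. Then $2A_g\subset gE(3)$.

We claim that if $g\ne h$ are returns of $B(1)$, with $|A_h|\le|A_g|$ and $2A_h\cap A_g\neq\emptyset$, then $|A_h|\le|A_g|/10$. To see this, take $\zeta\in 2A_h\cap A_g$. By \eqref{eq:Cover}, a line from $\zeta$ to the opposite end of $B(1)$ lies in both $gB(3)$ and $hB(3)$. So $f=g^{-1}h$ is a return of $B(3)$, and it either expands or contracts $h^{-1}\zeta$. Thus $|f'(h^{-1}\zeta)|$ is at most $Ce^{-D_0}$ or at least $e^{D_0}/C$. By the chain rule, this derivative is comparable to $|A_h|/|A_g|\le1$. The claim follows.

Next, a connected union of finitely many of these arcs lies in $2A$, where $A$ is the longest of them. This follows by induction on the number of arcs. Remove $A$. Each remaining component meets $A$ and lies in $2A'$ for its own longest arc $A'$. By the claim, that component has length at most $|A|/5$.

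Every $A_g$ has length at most $Cre^{-D_0}$. By compactness, the arcs $A_g$ therefore cannot cover a closed arc of length $\theta r$. Move each of the four endpoints of the ends of $B(1)$ inward by at most $\theta r$, to a point lying in no $A_g$. Call the resulting box $B$. If $g$ is a return of $B$, then the image of the contracted end meets an end of $B$ and avoids the endpoints of that end. So it lies in its interior. The same holds for $g^{-1}$. Thus $B$ is $\theta$-nice.
\end{proof}

\subsection{Codes and geodesic length}
Fix a $\theta$-nice box $B=I\times J$. For a closed geodesic $\gamma$, let $Z(\gamma)$ be the set of its lifts in $B$. Put $p=(1+\theta)/(1-\theta)$.

\begin{lem}\label{lem:Length}
The box $B$ carries a band system in which every $Z(\gamma)$ is a configuration. There are weights $W_a=W_{a^*}\in(0,\theta]$ with $\sum_{\{a,a^*\}}W_a\le p$ so that, if $Z(\gamma)\neq\emptyset$, then
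\[
 e^{-l(\gamma)}\le\prod_{\{a,a^*\}}W_a^{\,|Z(\gamma)\cap B_a|}.
\]
\end{lem}

\begin{proof}
Niceness gives the following \emph{nesting property}. Suppose a line with endpoint $\xi$ lies in two distinct translates of $B$. Then, of the two ends containing $\xi$, one lies in the interior of the other.

For a return $g$, with $E,E'$ as in the definition, write $a_g=gE$. Note that $a_{g^{-1}}=g^{-1}\bar E'$. Suppose $a_g$ and $a_h$ meet and $g\neq h$. A line from a common point to the opposite end of $B$ lies in both $gB$ and $hB$. So one arc lies in the interior of the other, say $a_g\subset\Int a_h$. Then $f=h^{-1}g$ is a return and $a_g=h(a_f)$, which gives $|a_g|\le|a_h|/2$. Hence every $a_g$ lies in a maximal arc of this kind. The maximal arcs are disjoint, and we take them as blocks.

In the same situation, $a_{g^{-1}}=f^{-1}(a_{h^{-1}})$ is properly contained in $a_{f^{-1}}$. So $a_g$ is maximal if and only if $a_{g^{-1}}$ is. For a block $a=a_g$, set $g_a=g$ and $a^*=a_{g^{-1}}$. We have $a^*\ne a$, because $g\neq g^{-1}$. Arcs of generation $j$ have length at most $2\pi\theta^j$. So this is a band system.

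Let $P\in Z(\gamma)$ have endpoint $\xi$. Let $g_\gamma$ be the generator of the stabilizer of $P$ whose attracting fixed point is $\xi$. Then $\xi$ is interior to $a_{g_\gamma}$, and hence to a block. The set of all lifts is $\Gamma$-invariant, so $Z(\gamma)$ is a configuration.

Let $n=|Z(\gamma)|$. The elements $h\in\Gamma$ with $P\in hB$ are totally ordered by the nesting of the ends containing $\xi$. The group $\langle g_\gamma\rangle$ acts on them preserving this order, and $h\mapsto h^{-1}P$ identifies its orbits with $Z(\gamma)$. So there are consecutive elements $1=h_0,h_1,\dots,h_n=g_\gamma$. Because they are consecutive, $h_{i-1}^{-1}h_i=g_{a_i}$, where $a_i$ is the block containing $h_{i-1}^{-1}\xi$. Put $w_a=\max_{E_a}|g_a'|$. By the chain rule,
\[
 e^{-l(\gamma)}=|g_\gamma'(\xi)|\le w_{a_1}\cdots w_{a_n}.
\]
Repeat this with the other endpoint of $P$. The two products together use each endpoint of each line of $Z(\gamma)$ once. So
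\[
 e^{-2l(\gamma)}\le\prod_a w_a^{\,|Z(\gamma)\cap B_a|}.
\]
Now set $W_a=\sqrt{w_aw_{a^*}}$. For a block $a$ in an end $E'$, niceness gives $w_a\le p|a|/|E'|$. So the $w_a$ in each end sum to at most $p$. The bound on $\sum W_a$ follows from $W_a\le(w_a+w_{a^*})/2$.
\end{proof}

\subsection{Summing over codes}\label{sec:Sum}
For $n\ge1$, let $F(n,k)$ be the sum of $e^{-l(\gamma)}$ over all primitive closed geodesics with $|Z(\gamma)|=n$ and $\lambda_1(Z(\gamma))\le k$.

\begin{lem}\label{lem:Sum}
For every $\eta\in(0,1)$ there are $\theta_0,c,n_0>0$ with the following property. If $B$ is $\theta$-nice with $\theta\le\theta_0$, and if $n\ge n_0$ and $k\le2(1-\eta)\sqrt n$, then $F(n,k)\le e^{-cn}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:Injective}, each code comes from at most one geodesic. Put $\mu^a=\lambda(Z(\gamma)\cap B_a)$. Then $\mu^a=\mu^{a^*}$, and $\sum_{\{a,a^*\}}|\mu^a|=n$. By (T2) and (T3), the number of codes with given shapes $\mu^a$ and given total shape $\lambda$ is at most
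\[
 \Big\langle s_\lambda,\prod_{a\subset I}s_{\mu^a}\Big\rangle\Big\langle s_\lambda,\prod_{a\subset J}s_{\mu^a}\Big\rangle,
\]
where the $s_\mu$ are Schur functions. This number does not change if we transpose all the shapes. After transposing, $\lambda$ has at most $k$ rows. The corresponding $s_\lambda$ are orthonormal characters of $U(k)$. So the sum over $\lambda$ equals
\[
 \int_{U(k)}\prod_{a\subset I}s_{\mu^a}(U)\prod_{a\subset J}s_{\mu^a}(U^{-1})\,dU.
\]

Multiply by the weight from Lemma \ref{lem:Length}, and sum over one partition for each pair $\{a,a^*\}$. We use the Cauchy identity
\[
 \sum_\mu(tW)^{|\mu|}s_\mu(U_1)s_\mu(U_2)=\exp\sum_{j\ge1}\frac{(tW)^j}{j}\tr(U_1^j)\tr(U_2^j),
\]
with $U_1,U_2\in\{U,U^{-1}\}$. We have $\sum W_a^j\le p\theta^{j-1}$ and $|\tr(U^j)|\le k$. Replacing each coefficient in the exponent by an upper bound for its absolute value, we get
\[
 F(n,k)\le[t^n]\int_{U(k)}\exp\Big(pt\,|\tr U|^2+pk^2\sum_{j\ge2}\frac{\theta^{j-1}t^j}{j}\Big)\,dU.
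\]

By \cite{Rai}, we have $\frac1{j!}\int_{U(k)}|\tr U|^{2j}\,dU=\mathbb P(\Lambda_j\le k)$. The exponential of the second term is a series with non-negative coefficients. Evaluating it at $t=\theta^{-1/4}$ shows that, for small $\theta$, its coefficient of $t^i$ is at most $\theta^{i/4}e^{2k^2\sqrt\theta}$. Since $k^2\le4n$,
\[
 F(n,k)\le\big(pe^{8\sqrt\theta}\big)^n\sum_{j=0}^n\theta^{(n-j)/4}\,\mathbb P(\Lambda_j\le k).
\]

If $j\ge(1-\eta)n$, then $k\le2\sqrt{1-\eta}\,\sqrt j$. By \eqref{eq:Ulam}, the probability is then at most $e^{-c_1n}$ for large $n$, where $c_1>0$ depends only on $\eta$. Choose $\theta_0$ so that $\theta^{\eta/4}\le e^{-c_1}$ and $pe^{8\sqrt\theta}\le e^{c_1/3}$ whenever $\theta\le\theta_0$. Then every term of the sum is at most $e^{-c_1n}$. Hence $F(n,k)\le(n+1)e^{-2c_1n/3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Below}}
Choose $\eta$ with $(1-\eta)^4>1-\epsilon$, and take $\theta\le\min(\eta,\theta_0)$. Fix boxes $B^1,\dots,B^N$ as in Lemma \ref{lem:NiceBoxes}. Let $n_i(\gamma)$ be the number of lifts of $\gamma$ in $B^i$. We discard three sets of geodesics from $\G^c(L)$. For large $L$, each has at most $e^{(1-\delta)L}$ elements, for some $\delta>0$.

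First, discard the geodesics with $l(\gamma)<(1-\eta)L$.

Second, discard those for which, for some $i$,
\[
 n_i(\gamma)<(1-\eta)\,\frac{l(\gamma)\,m(B^i)}{\pi^2|\chi|}.
\]
Here we use Kifer's large deviation theorem \cite{Kif}. It says that for a continuous function on $T^1\S$, the closed geodesics along which its average differs from its $\nu$-average by a fixed amount are exponentially rare. To apply it, approximate the indicator of $B^i$ from below by a continuous function of lines. Spread this function along each line, and sum over $\Gamma$. By \eqref{eq:Liouville}, the resulting function has $\nu$-average as close as we like to $m(B^i)/(\pi^2|\chi|)$.

The remaining geodesics satisfy
\[
 n_i(\gamma)\ge n_*:=(1-\eta)^4\frac{r^2L}{\pi^2|\chi|}\qquad\text{for all } i.
\]

Third, discard those for which some $B^i$ contains no clique of more than $2(1-\eta)\sqrt{n_i(\gamma)}$ lifts. By Lemma \ref{lem:Sum}, their number is at most $Ne^L\sum_{n\ge n_*}e^{-cn}$. Since $n_*$ is a positive multiple of $L$, this is small enough.

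For every geodesic that is left, the cliques in the $N$ boxes together form a clique. So
\[
 \omega(\gamma)\ge2N(1-\eta)\sqrt{n_*}=\frac{2rN}{\pi}(1-\eta)^3\sqrt{L/|\chi|}\ge(1-\eta)^4\sqrt{L/|\chi|}.
\]
This is larger than $k$, so $\G^c_\omega(L,k)$ consists of discarded geodesics. \qed

\section{Upper bound for typical geodesics}\label{sec:Above}

It remains to prove the second main theorem.

\begin{thmabove}
For every $\epsilon>0$, all but $o(e^L/L)$ of the geodesics $\gamma\in\G^c(L)$ satisfy $\omega(\gamma)\le(1+\epsilon)\sqrt{L/|\chi|}$.
\end{thmabove}

We first cover an arbitrary clique by small boxes. We then bound cliques for a union of independent random segments. Finally, we compare a closed geodesic with such a union.

\subsection{Covering a clique by small boxes}
The inradius of a hyperbolic triangle is less than $1$. So the $1$-neighborhoods of any three lines in a clique have a common point. These neighborhoods are convex, and Helly's theorem gives a point common to all of them. Hence every clique has a $\Gamma$-translate whose lines pass within $R=1+\operatorname{diam}\S$ of $o$.

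Let $\K$ be the set of lines that pass within $R+1$ of $o$. We say that two lines are \textbf{$\rho$-close} if their endpoints can be matched so that each moves by at most $\rho$.

\begin{lem}\label{lem:Covering}
For each integer $Q\ge1$ and each small $\rho>0$, there is a family $\mathcal B$ of at most $CQ^4\rho^{-2}$ boxes meeting $\K$, whose ends have lengths between $\rho/Q$ and $5\rho$, with the following property. For every clique $Z\subset\K$, there are boxes $B_i\in\mathcal B$ that cover all lines $(\rho/Q)$-close to a line of $Z$, and
\[
 \sum_i\sqrt{m(B_i)}\le\frac\pi2+C(Q^{-1/2}+\rho).
\]
\end{lem}

\begin{proof}
Represent lines by real pairs $(u,v)$. Then $\K$ is represented by a strip $c\le v-u\le2\pi-c$. The lines of $Z$ can be labeled so that
\[
 u_1<\dots<u_k<v_1<\dots<v_k<u_1+2\pi,\qquad 0\le u_1<2\pi.
\]
Join the points $(u_1,v_1),\dots,(u_k,v_k),(v_1,u_1+2\pi)$ by straight segments. This is a monotone path in the strip, along which $u+v$ increases by $2\pi$.

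We claim that every monotone polygonal path in the strip with these two endpoints satisfies
\begin{equation}\label{eq:Calibration}
 \int\frac{\sqrt{du\,dv}}{2\sin\frac{v-u}2}\le\frac\pi2.
\end{equation}
The integrand is M\"obius invariant, and it vanishes where $u$ or $v$ is constant. Pass to the upper half-plane, sending $u_1$ to $0$ and $v_1$ to $\infty$. The two endpoints of the moving line become $e^a$ and $-e^{-b}$, with $a$ and $b$ non-decreasing. With $\sigma=(a+b)/2$, the integrand is
\[
 \frac{\sqrt{da\,db}}{2\cosh\sigma}\le\frac{d\sigma}{2\cosh\sigma}.
\]
The right side has total integral $\pi/2$ over $\mathbb R$, which proves the claim.

Cut the path into at most $C/\rho$ pieces, on each of which $u+v$ increases by at most $\rho$. Enlarge the bounding box of each piece, by between one and two steps on each side, to a box $B_i$ of the grid with mesh $\rho/Q$. If the piece has increments $\Delta u$ and $\Delta v$, then $B_i$ has sides at most $\Delta u+4\rho/Q$ and $\Delta v+4\rho/Q$. The density of $m$ varies on $B_i$ by a factor of at most $1+C\rho$. So $\sqrt{m(B_i)}$ is at most $1+C\rho$ times the integral in \eqref{eq:Calibration} along the chord of the piece, plus $C\rho Q^{-1/2}$. Now sum over $i$, and apply \eqref{eq:Calibration} to the path formed by the chords. We take $\mathcal B$ to consist of all grid boxes that can arise in this way.
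\end{proof}

\subsection{Close returns}
For $g\in\Gamma\setminus\{1\}$, let $V_g(\rho)$ be the set of $P\in\K$ for which $gP$ lies in $\K$ and is $\rho$-close to $P$.

\begin{lem}\label{lem:Returns}
For all small $\rho$ and all $D\ge0$,
\[
 \sum_{D\le d(o,go)<D+1}m(V_g(\rho))\le C\rho^2.
\]
\end{lem}

\begin{proof}
Either $g$ moves each endpoint of $P$ by at most $\rho$, or it nearly exchanges them.

Suppose first that $D$ is bounded, so that there are finitely many $g$. Each is hyperbolic, so the points that it moves by at most $\rho$ have measure $O(\rho)$. None exchanges the endpoints of a line, so the second case does not occur for small $\rho$. We may therefore assume that $D$ is large. Let $u$ be the endpoint of $P$ that $g$ expands, and $v$ the endpoint that it contracts.

In the first case, $|gu-u|\le\rho$ confines $u$ to a set of measure $O(\rho e^{-D})$, and $|gv-v|\le\rho$ confines $v$ to a set of measure $O(\rho)$. There are $O(e^D)$ elements $g$, so the total is $O(\rho^2)$.

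In the second case, $|gu-v|\le\rho$ and $|gv-u|\le\rho$. The point $u$ lies within $Ce^{-D}$ of $\xi_g$, and it determines $v$ up to $\rho$. So each $g$ contributes $O(\rho e^{-D})$. It remains to show that only $O(\rho e^D)$ elements contribute.

Since $gv$ lies within $Ce^{-D}$ of $\xi_{g^{-1}}$, we have $|\xi_g-\xi_{g^{-1}}|\le\rho+Ce^{-D}$. On the other hand,
\[
 2<|\tr g|=2\cosh\Big(\frac{d(o,go)}2\Big)\,\Big|\sin\frac{\xi_g-\xi_{g^{-1}}}2\Big|.
\]
Hence $D\ge2\log(1/\rho)-C$, and $|\xi_g-\xi_{g^{-1}}|\le2\rho$.

Choose a $1$-dense set of $O(1/\rho)$ points on the circle of radius $\log(1/\rho)$ about $o$. The segments $[o,go]$ and $[o,g^{-1}o]$ both pass within $C$ of one of these points, say $q$. Applying $g$ to the second segment, we see that $[o,go]$ passes near $gq$, at distance about $\log(1/\rho)$ from $go$. So
\[
 d(q,gq)\le D-2\log(1/\rho)+C.
\]
Since $\S$ is compact, there are $O(\rho^2e^D)$ such $g$ for each $q$. This gives $O(\rho e^D)$ elements in all.
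\end{proof}

\subsection{Cliques of independent segments}
The \textbf{foot} of a line is its closest point to $o$. For a geodesic segment $\alpha$ in $\S$, let $\Pi(\alpha)$ be the set of lines in $\K$ that contain a lift of $\alpha$ passing through their foot. If $\alpha$ has length $t$, then $\Pi(\alpha)$ has at most $C(t+1)$ elements. Call $\alpha$ \textbf{random} if its initial vector has law $\nu$. By \eqref{eq:Liouville}, a random segment satisfies
\begin{equation}\label{eq:Intensity}
 \mathbb E\,|\Pi(\alpha)\cap A|=\frac{t\,m(A)}{\pi^2|\chi|}\qquad\text{for measurable }A\subset\K.
\end{equation}

\begin{lem}\label{lem:Independent}
Fix $\eta>0$ and $C_0>1$. Let $\alpha_1,\dots,\alpha_N$ be independent random segments of length $t$, where $1\le t\le C_0\log L$ and $L/C_0\le Nt\le2L$. With probability tending to $1$ as $L\to\infty$, the following holds. If a clique $Z\subset\K$ injects into $\bigsqcup_j\Pi(\alpha_j)$ with each line $L^{-3}$-close to its image, then
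\[
 |Z|\le(1+\eta)\sqrt{Nt/|\chi|}.
\]
\end{lem}

\begin{proof}
Take $\rho=L^{-2/5}$, a large constant $Q$, and $\mathcal B$ as in Lemma \ref{lem:Covering}. We show that three events hold with probability tending to $1$.

(i) \emph{Lines coming from different segments have endpoints more than $2L^{-3}$ apart.} By \eqref{eq:Intensity} and independence, the expected number of pairs violating this is $O(L^2\cdot L^{-3})$.

(ii) \emph{At most $L^{1/4}$ lines are $5\rho$-close to another line from the same segment.} Such a pair has the form $P,gP$ with $d(o,go)\le t+C$. By \eqref{eq:Intensity} and Lemma \ref{lem:Returns}, the expected number of these lines is $O(Nt^2\rho^2)=O(L^{1/5}\log L)$. Now apply Markov's inequality.

(iii) For $B\in\mathcal B$, let $Y_B$ be the set of lines that are the only line of their segment in $B$. \emph{For every $B\in\mathcal B$, each clique in $Y_B$ has size at most}
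\[
 (2+\eta)\sqrt{(1+C\rho)\frac{Nt\,m(B)}{\pi^2|\chi|}}.
\]
To prove this, put $q=(1+C\rho)\,t\,m(B)/(\pi^2|\chi|)$, which is less than $1$. Each segment contributes at most one line to $Y_B$. By \eqref{eq:Intensity}, the law of that line is at most $q$ times the uniform probability measure on $I\times J$. So $Y_B$ can be coupled inside a set consisting of a $\mathrm{Binomial}(N,q)$ number of independent uniform points. The mean $Nq$ is at least a constant times $L^{1/5}$. By \eqref{eq:Ulam} and the binomial tail bound, the estimate fails for $B$ with probability at most $\exp(-L^{1/20})$, for large $L$. There are only polynomially many boxes.

Assume (i)--(iii), and cover the image of $Z$ by boxes $B_i$ as in Lemma \ref{lem:Covering}. Discard the lines counted in (ii). The remaining image lines in $B_i$ lie in $Y_{B_i}$, and so come from different segments. By (i), their endpoints are in the same cyclic order as those of the corresponding lines of $Z$. So they form a clique. By (iii),
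\[
 |Z|\le L^{1/4}+\frac{(2+\eta)(1+C\rho)}{\pi}\sqrt{\frac{Nt}{|\chi|}}\,\Big(\frac\pi2+C(Q^{-1/2}+\rho)\Big).
\]
For $Q$ and $L$ large, this is the required bound.
\end{proof}

\subsection{Cutting an orbit into independent segments}
Let $\phi_t$ be the geodesic flow. Let $h_\sigma$ and $h^-_\sigma$ be the unstable and stable horocycle flows, so that $\phi_th_\sigma=h_{e^t\sigma}\phi_t$. We use effective equidistribution of expanding horocycles, a consequence of exponential mixing \cite{Rat2,KM}. There is a $\kappa>0$ so that, for every unstable horocyclic arc with length in $[1,2]$, the image under $\phi_t$ of its uniform measure integrates each $1$-Lipschitz function to within $Ce^{-\kappa t}$ of its $\nu$-integral.

\begin{lem}\label{lem:Coupling}
There is a constant $A\ge5$ so that the following holds for large $L$, with $T=A\log L$. Let $[a_j,a_j+t]$, for $1\le j\le N\le L$, be intervals with $a_1\ge T$ and $a_{j+1}\ge a_j+t+T$. Then a vector $x$ of law $\nu$ can be coupled with independent vectors $y_1,\dots,y_N$ of law $\nu$ so that, with probability $1-o(1)$,
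\[
 d(\phi_{a_j+s}x,\phi_sy_j)\le L^{-4}\qquad\text{for all $j$ and all }0\le s\le t.
\]
\end{lem}

\begin{proof}
Put $\beta=e^{-\kappa'T}$, where $\kappa'=\min(\kappa,1)/4$. Choose $A$ so that $\beta\le L^{-5}$.

\textbf{Step 1.} Let $w$ be uniform on the image of an unstable arc with length in $[1,2]$ under $\phi_\tau$, where $\tau\ge T/2$. We claim that $w$ can be coupled with a vector of law $\nu$ so that, with probability $1-O(\beta)$, their entire forward orbits stay within $O(\beta)$ of each other.

By equidistribution and Kantorovich duality, we can couple $w$ with a vector $y$ of law $\nu$ so that $d(w,y)\le\beta$ with probability $1-O(\beta)$. Let $\sigma$ be independent and uniform in $[0,1]$. The arc carrying $w$ is long, so the law of $h_\sigma w$ is within $O(\beta)$ of the law of $w$ in total variation.

When $d(w,y)\le\beta$, the vectors $h_\sigma w$ and $h_{\psi(\sigma)}y$ lie in a common weak stable leaf at distance $O(\beta)$. Here $\psi$ is a M\"obius map that is $O(\beta)$-close to the identity in $C^1$. So $\psi(\sigma)$ agrees, with probability $1-O(\beta)$, with a uniform $\sigma'\in[0,1]$ that is independent of $(w,y)$. The vector $h_{\sigma'}y$ has law $\nu$, and the claim follows.

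\textbf{Step 2.} Write $x=h_\sigma x_0$, where $x_0$ has law $\nu$ and $\sigma$ is independent and uniform in $[0,1]$. Let $\mathcal F_\tau$ be generated by $x_0$ and the first $\lfloor\tau/\log2\rfloor$ binary digits of $\sigma$. Given $\mathcal F_\tau$, the vector $\phi_\tau x$ is uniform on an unstable arc with length in $[1,2]$.

Put $\tau_0=0$ and $\tau_j=a_j+t+T/2$. Truncating $\sigma$ gives an $\mathcal F_{\tau_j}$-measurable orbit segment $b_j$ that stays within $Ce^{-T/2}$ of the orbit of $x$ on $[a_j,a_j+t]$. We have $a_j-\tau_{j-1}\ge T/2$. So by Step 1, given $\mathcal F_{\tau_{j-1}}$, the segment $b_j$ can be coupled with a random segment so that the two are $O(\beta)$-close with probability $1-O(\beta)$.

As in \cite{BP}, realize these couplings one at a time. That is, choose the initial vector $y_j$ as a function of $\mathcal F_{\tau_{j-1}}$, $b_j$ and a fresh independent random variable. Given $\mathcal F_{\tau_{j-1}}$ and the earlier fresh variables, $y_j$ has law $\nu$, while $y_1,\dots,y_{j-1}$ are determined. So the $y_j$ are independent. The total probability of failure is $O(N\beta)=o(1)$.
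\end{proof}

\subsection{Proof of Theorem \ref{thm:Above}}
Let $\mathcal E$ be the set of primitive closed geodesics with
\[
 L-1\le l(\gamma)\le L\qquad\text{and}\qquad\omega(\gamma)>(1+\epsilon)\sqrt{L/|\chi|}.
\]
It is enough to show that $\#\mathcal E=o(e^L/L)$. Indeed, we may apply this with $L,L-1,\dots,L-j$ in place of $L$, for any fixed $j$, and only $O(e^{L-j}/L)$ geodesics are shorter.

Take $T=A\log L$ as in Lemma \ref{lem:Coupling}. Say that $x\in T^1\S$ \textbf{shadows} $\gamma$ if $\gamma$ has a unit speed parametrization with $d(\dot\gamma(s),\phi_sx)\le L^{-4}$ for $T\le s\le L-T$.

\textbf{Step 1: the vectors that shadow some $\gamma\in\mathcal E$ have measure $o(1)$.} Fix a large integer $M$. Cut $[T+1,L-T-1]$ into intervals whose lengths are alternately $M(T+2)$ and $T+2$, leaving a remainder of length $O(\log L)$. Extend each interval by $1$ at both ends. The long intervals then satisfy the hypotheses of Lemma \ref{lem:Coupling}, and so do the short ones. Their total lengths are $(\frac M{M+1}+o(1))L$ and $(\frac1{M+1}+o(1))L$.

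Apply Lemmas \ref{lem:Coupling} and \ref{lem:Independent} to each of the two families. Their conclusions hold for $x$ with probability $1-o(1)$. Suppose they hold and that $x$ shadows $\gamma$, where $L-1\le l(\gamma)\le L$. Take a largest clique of lifts of $\gamma$, translated so that its lines pass within $R$ of $o$. The foot of each line occurs at a unique parameter in $[0,l(\gamma))$. Apart from $O(\log L)$ lines, this parameter lies in one of the unextended long or short intervals.

On the $j$-th extended long interval, $\gamma$ stays within $2L^{-4}$ of the $j$-th independent segment $\alpha_j$. So each line whose foot occurs in the unextended interval is $L^{-3}$-close to a line of $\Pi(\alpha_j)$. This correspondence is equivariant, and hence almost surely injective. Thus Lemma \ref{lem:Independent} bounds the part of the clique that comes from long intervals. The same applies to short intervals. Therefore,
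\[
 \omega(\gamma)\le(1+\eta)(1+M^{-1/2})\sqrt{L/|\chi|}+O(\log L).
\]
For $\eta$ small and $M$, $L$ large, this shows that $\gamma\notin\mathcal E$.

\textbf{Step 2: passing to closed geodesics.} Parametrize each $\gamma\in\mathcal E$. For integers $0\le j\le L-2$ and a small constant $c$, set
\[
 U_{\gamma,j}=\big\{h_\sigma h^-_{\sigma'}\phi_\tau\dot\gamma(j)\ \big|\ |\sigma|\le ce^{-L},\ |\sigma'|\le c,\ |\tau|\le c\big\}.
\]
Then $\nu(U_{\gamma,j})\ge e^{-L}/C$. For $x\in U_{\gamma,j}$ and $0\le s\le L$,
\[
 d\big(\phi_sx,\dot\gamma(j+\tau+s)\big)\le Ce^{-\min(s,L-s)}.
\]
In particular, $x$ shadows $\gamma$.

Each $x$ lies in at most $C$ of these sets. To see this, lift $x$ to $\tilde x\in T^1\HH$. If $x\in U_{\gamma,j}$, then a lift of $\gamma$ follows the orbit of $\tilde x$ up to time $L$. Its primitive translation moves the base point of $\tilde x$ to within $C$ of the base point of $\phi_L\tilde x$. There are boundedly many such elements of $\Gamma$. Each determines $\gamma$, and determines $j$ up to boundedly many choices.

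By Step 1, it follows that
\[
 \#\mathcal E\cdot(L-2)\,e^{-L}\le C\,\nu\Big(\bigcup_{\gamma,j}U_{\gamma,j}\Big)=o(1).
\]
This proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:Transition}}
The upper bound was proved in Section \ref{sec:CountingCodes}. For the lower bound, fix $\epsilon>0$ and put $L'=|\chi|k^2/(1+\epsilon)^2$, so that $L'\le L$. By Theorem \ref{thm:Above}, as $k\to\infty$,
\[
 \#\G^c_\omega(L,k)\ge\#\G^c_\omega(L',k)\sim\frac{e^{L'}}{2L'}.
\]
Since $\epsilon$ is arbitrary, the bound follows. \qed

\end{document}
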